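\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\cc{{\mathbb C}}
\def\nn{{\mathbb N}}
\def\ee{{\mathbb E}}
\def\cn{{\mathcal N}}
\def\ct{{\mathcal T}}
\def\cs{{\mathcal S}}
\def\cp{{\mathcal P}}
\def\one{{\mathbf 1}}
\def\ez{\varepsilon}
\def\ls{\lesssim}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\mathop{\rm Tr}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\negl{O(\tau^{-\infty})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Continuity of the Density of States in All Dimensions
for Schr\"odinger Operators with Decaying Correlations
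\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 47B80; Secondary 35J10, 82B44, 46L52.
\endgraf{\it Key words and phrases}. Schr\"odinger operator, integrated
density of states, log-H\"older continuity, complex momentum,
renormalization, noncommutative Khintchine inequality.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.} Let $d\ge2$ and let $V$ be a bounded stationary
potential on $\rr^d$ whose correlations of all orders decay faster than any
power. We prove that the integrated density of states of $-\Delta+V$ is
continuous at every energy, and in fact locally log-H\"older continuous with
every exponent less than $1$. No independence, monotonicity or regularity of
the distribution of $V$ is assumed. For $d=5$, log-H\"older continuity is
obtained under the sole condition that the averages of $V$ over cubes of side
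$R$ have variance $O(R^{-\beta})$ for some $\beta>1$. The proofs use a
parametrix for the operator at a large complex momentum in place of the
quantitative unique continuation that confines the theorem of Bourgain and
Klein to $d\le3$. Applications are given to displacement and alloy models with
singular distributions, to bounded functions of Poisson and Gaussian fields,
and to deterministic potentials generated by Weyl chamber flows.
\end{minipage}
\end{center}

\section{Introduction\label{s1}}

The integrated density of states of an ergodic Schr\"odinger operator
$H=-\Delta+V$ counts the states per unit volume below a given energy. It is
the distribution function of a measure $\nu$, and an atom of $\nu$ is an
energy at which $H$ has a positive density of square integrable
eigenfunctions. On $\zz^d$ and on $\rr$, Craig and Simon \cite{cs1,cs2}
proved that $\nu([E-\ez,E+\ez])\le C/\log(1/\ez)$; see also \cite{ds}. Whether
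$\nu$ is free of atoms on $\rr^d$ is one of the problems in the list of Simon
\cite{si}. For bounded potentials, Bourgain and Klein \cite{bkl} gave a
positive answer when $d=2$ and $d=3$, with the respective moduli
$[\log(1/\ez)]^{-1/4}$ and $[\log(1/\ez)]^{-1/8}$. Their argument rests on the
quantitative unique continuation principle of Bourgain and Kenig \cite{bke} and
requires $\frac43(d-1)<d$, that is, $d<4$.

In higher dimensions, the known results for random potentials use a special
structure of the randomness. For alloy models with a nonnegative single site
potential, the Wegner estimate of Combes, Hislop and Klopp \cite{chk} transfers
the continuity of the single site distribution to $\nu$. For arbitrary single
site distributions, Germinet and Klein \cite{gk} obtained log-H\"older
continuity in the region of localization near the bottom of the spectrum. Both
arguments vary local parameters on which $V$ depends monotonically.

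In this paper we show that decay of correlations is enough, in every dimension
and at every energy. Let $V$ be a bounded stationary potential on $\rr^d$,
$d\ge2$, whose correlations of all orders decay faster than any power. We prove
in Theorem \ref{t5.1} that, for every $\kappa\in(0,1)$ and locally uniformly in
$E$,
\begin{equation}\label{1.1}
\nu([E-\ez,E+\ez])\le C\,[\log(1/\ez)]^{-\kappa},\qquad 0<\ez<1/2 .
\end{equation}
Potentials that are stationary only under $\zz^d$ are included if their moment
functions are smooth along the diagonal. For $d=2,3$, \eqref{1.1} raises the
exponents of \cite{bkl}, on this class, to any number below the Craig--Simon
exponent $1$. For $d=5$, we prove in Theorem \ref{t5.2} that a mild condition on
the covariance alone gives log-H\"older continuity. We do not solve the problem
of Simon for arbitrary ergodic potentials: both theorems need a quantitative
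rate of decorrelation.

The proof has two steps. In the first, we replace $D=-i\nabla$ by $D+ze$, where
$e$ is a unit vector and $z\in\cc$, as Thomas \cite{th} did for periodic
potentials. For real $z$ the density of states is unchanged. Subharmonicity,
which is also the source of the logarithm in \cite{cs1,cs2}, then shows that a
concentration of $\nu$ near $E$ produces many small singular values at
$z=i\tau$, for large $\tau$. The symbol $(\xi+i\tau e)^2$ vanishes on a sphere
of codimension two and is $O(1)$ on a set of measure about $\tau^{d-4}$. For
$d\ge4$ this set is not small, and the potential cannot be treated there as a
perturbation.

The second step deals with this set by finitely many renormalizations. Each of
them moves the mean of the perturbation into the symbol and compresses the
rest to a thinner neighborhood of the new zero set. Since the codimension is
two, square root cancellation makes the perturbation shrink at the same rate as
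the neighborhood. The effective coupling therefore stays of order $1/\tau$,
while the measure of the exceptional set drops below any power of $1/\tau$. That
a random potential becomes small after compression to a thin frequency shell
goes back to Schlag, Shubin and Wolff \cite{ssw} and Bourgain \cite{bo}; Black,
Drogin and Hern\'andez \cite{bdh} obtained estimates of this kind from the
noncommutative Khintchine inequality. To dispense with independence, we use a
combinatorial argument of Pisier \cite{pi}.

The paper is arranged as follows. Section \ref{s2} contains the assumptions on
$V$, the trace per unit volume and a moment inequality for sums of random
operators. In Section \ref{s3} we bound $\nu$ in terms of the error of a
parametrix at a complex momentum (Proposition \ref{p3.1}). The parametrix is
built in Section \ref{s4} (Proposition \ref{p4.3}). The two main theorems are
proved in Section \ref{s5}, and Section \ref{s6} is devoted to examples.

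We close with some notation. We write $X\ls Y$ if $X\le CY$ with $C$
independent of the large parameter $\tau$, of $\ez$ and of the energy $E$ in a
fixed interval $[-E_0,E_0]$. A quantity is $\negl$ if it is $\ls\tau^{-N}$ for
every $N$. The operator norm on $L^2(\rr^d)$ is $\|\cdot\|$, and $S_p$ is the
Schatten class. We use the same letter for a function $m(\xi)$ and the Fourier
multiplier $m(D)$, and $\one_B$ is multiplication by the indicator of
$B\subset\rr^d$. Cubes have sides parallel to the axes, $\lambda B$ is the
concentric dilate of a cube $B$, and $Q=[0,1)^d$. For $\zeta\in\cc^d$ we put
$\zeta^2=\sum_j\zeta_j^2$.

\section{Preliminaries\label{s2}}

In this section we state the hypotheses and collect two general tools.

\subsection{Assumptions on potentials}

Let $d\ge2$, and let $\Omega$ be a standard probability space with a measure
preserving action $\{T_n\}_{n\in\zz^d}$. Expectation is denoted by $\ee$.

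\medskip
\noindent{\bf Assumption (A).} The function $V:\Omega\times\rr^d\to\rr$ is
jointly measurable, $|V|\le V_0$, and $V(T_n\omega,x)=V(\omega,x+n)$ for all
$n\in\zz^d$.

\medskip
\noindent{\bf Assumption (B).} For all $k,l,N\in\nn$ there is a constant $C$
such that
$$
\bigg|\,{\rm Cov}\bigg(\prod_{i=1}^kV(x_i),\ \prod_{j=1}^lV(y_j)\bigg)\bigg|
\le C\Big(1+\min_{i,j}|x_i-y_j|\Big)^{-N}
$$
for all $x_1,\dots,x_k,y_1,\dots,y_l\in\rr^d$.

\medskip
\noindent{\bf Assumption (C).} For every $k\in\nn$, the periodic function
$x\mapsto\ee\prod_{i=1}^kV(x+y_i)$ is smooth, and each of its derivatives is
bounded uniformly in $y_1,\dots,y_k$.

\begin{rem}\label{r2.1}
If the law of $V$ is invariant under all translations of $\rr^d$, the function
in Assumption (C) is constant. In this case (C) holds without any regularity
of $V$. It also holds if $V(\omega,\cdot)$ is smooth and each derivative is
bounded uniformly in $\omega$ and $x$.
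\end{rem}

Assumption (A) is in force throughout.

\subsection{Covariant operators and the density of states}

Let $\cn$ be the von Neumann algebra of essentially bounded measurable families
$A=\{A_\omega\}$ of operators on $L^2(\rr^d)$ that transform under $\zz^d$ in
the same way as multiplication by $V$. It contains $V$, the bounded Fourier
multipliers and the bounded Borel functions of $H=-\Delta+V$. The trace per unit
volume
$$
\ct(A)=\ee\tr(\one_QA\one_Q),\qquad A\ge0,
$$
is a faithful normal semifinite trace on $\cn$; see, for example, \cite{lpv}.
The density of states measure is
$$
\nu(I)=\ct(\one_I(H)).
$$
Put $\|A\|_2=[\ct(A^*A)]^{1/2}$. Then $\|XAY\|_2\le\|X\|\|A\|_2\|Y\|$, where the
operator norms are essential suprema over $\Omega$. Moreover,
\begin{equation}\label{2.1}
\|A\|_2^2=\frac1{|B|}\,\ee\|\one_BA\|_{S_2}^2,\qquad
\|m\|_2^2=(2\pi)^{-d}\int_{\rr^d}|m(\xi)|^2\,d\xi
\end{equation}
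for every cube $B$ with vertices in $\zz^d$ and every multiplier $m$.

The next lemma is a regularized form of the subharmonicity of the
Fuglede--Kadison determinant; compare \cite{br}.

\begin{lem}\label{l2.1}
Let $\Pi\in\cn$ be a projection of finite trace, $F$ a holomorphic function with
values in $\Pi\cn\Pi$, and $\ez>0$. Then $f(z)=\ct\log(F(z)^*F(z)+\ez^2)$,
computed in $\Pi\cn\Pi$, is smooth and subharmonic.
\end{lem}

\begin{proof}
Let $X=F^*F+\ez^2$. Then $\partial_zf=\ct(X^{-1}F^*F')$ and
$$
\partial_{\bar z}\partial_zf=\ct\big(X^{-1}(F')^*(1-FX^{-1}F^*)F'\big).
$$
Since $1-FX^{-1}F^*=\ez^2(FF^*+\ez^2)^{-1}\ge0$, this is nonnegative.
\end{proof}

\subsection{Sums of random operators}

For a random operator $x$, write $\|x\|_{(p)}=(\ee\|x\|_{S_p}^p)^{1/p}$. For a
finite family $\{x_n\}$ of such operators, put
$$
\Sigma_p=\max\bigg\{\Big\|\Big(\sum_nx_n^*x_n\Big)^{1/2}\Big\|_{(p)},\
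\Big\|\Big(\sum_nx_nx_n^*\Big)^{1/2}\Big\|_{(p)}\bigg\}.
$$
Let $z_n$ be independent variables, uniform on the unit circle and independent
of $\{x_n\}$. The noncommutative Khintchine inequality of Lust-Piquard
\cite{lp} gives
\begin{equation}\label{2.2}
\Big\|\sum_nz_nx_n\Big\|_{(p)}\le C_p\Sigma_p,\qquad 2\le p<\infty.
\end{equation}
When $\Theta=0$, the following lemma is due to Pisier \cite{pi}, and we follow
his proof.

\begin{lem}\label{l2.2}
Let $p\ge2$ be an even integer, let $\|x_n\|_{(p)}<\infty$ for all $n$, and put
$$
\Theta=\sum_{n_1,\dots,n_p\ {\rm distinct}}
\ee\tr\big(x_{n_1}^*x_{n_2}\cdots x_{n_{p-1}}^*x_{n_p}\big).
$$
Then $\|\sum_nx_n\|_{(p)}\le C_p(\Sigma_p+|\Theta|^{1/p})$.
\end{lem}

\begin{proof}
Let $x=\sum_nx_n$. For a partition $\pi$ of $\{1,\dots,p\}$, let $\Theta_\pi$ be
the sum of the same terms over all $(n_1,\dots,n_p)$ that are constant on each
block of $\pi$. By M\"obius inversion,
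$$
\Theta=\|x\|_{(p)}^p+\sum_\pi c_\pi\Theta_\pi,
$$
where $\pi$ runs over the partitions that have a block with at least two
elements, and the integers $c_\pi$ depend only on $\pi$.

For a block $\{i_1,\dots,i_b\}$ with $b\ge2$, the indicator of
$n_{i_1}=\cdots=n_{i_b}$ is the mean of
$z_{n_{i_1}}\cdots z_{n_{i_{b-1}}}z_{n_{i_b}}^{1-b}$. Use an independent copy of
$\{z_n\}$ for each such block. Then $\Theta_\pi$ becomes the expected trace of a
product of $p$ operators. A singleton of $\pi$ contributes $x$ or $x^*$, and each
other factor is a sum $\sum_nz_n^kx_n$ with $k\ne0$, or the adjoint of one. If
$\pi$ has $q$ singletons, the H\"older inequality and \eqref{2.2} yield
$|\Theta_\pi|\le C_p\|x\|_{(p)}^q\Sigma_p^{p-q}$. As $q\le p-2$, the Young
inequality finishes the proof.
\end{proof}

\section{The density of states and complex momenta\label{s3}}

In this section only Assumption (A) is used. Fix $E_0>0$. For $|E|\le E_0$, a
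unit vector $e\in\rr^d$ and $z\in\cc$, let
$$
U=V-E,\qquad H(z)=(D+ze)^2+U,
$$
with domain the Sobolev space $H^2(\rr^d)$. For $\tau\ge2$, let $\Pi$ be the
multiplier $\one_{\{|\xi|\le10\tau\}}$, so that $\ct(\Pi)\ls\tau^d$.

\begin{prop}\label{p3.1}
There are constants $C$ and $\tau_0$, depending only on $d$, $V_0$ and $E_0$,
with the following property. Let $\tau\ge\tau_0$ and $b\ge1$, and suppose that
$G,K\in\cn$ satisfy
$$
GH(i\tau)=1-K\ \text{ on }H^2(\rr^d),\qquad \|G\|\le\tau^b.
$$
Then, for all $\ez\in(0,1/2)$,
$$
\nu([E-\ez,E+\ez])\le C\|\Pi K\|_2^2+\frac{Cb\,\tau^d\log\tau}{\log(1/\ez)} .
$$
\end{prop}

\begin{proof}
We first remove the high momenta. Let $\Pi^\perp=1-\Pi$. If $|z|\le2\tau$ and
$|\xi|\ge10\tau$, then $|(\xi+ze)^2|\ge|\xi|^2/2$. Hence, for $\tau_0$ large,
$\Pi^\perp H(z)\Pi^\perp$ is invertible on the range of $\Pi^\perp$. Let $R(z)$
be its inverse, extended by zero. It maps $L^2$ into $H^2$, is holomorphic near
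the disc $|z|\le2\tau$, and satisfies $\|R(z)\|(1+V_0+E_0)\le1/4$. Define
$$
F(z)=\Pi H(z)\Pi-\Pi UR(z)U\Pi\in\Pi\cn\Pi .
$$
Then $\|F(z)\|\ls\tau^2$. Since $\Pi$ commutes with $(D+ze)^2$, we have
\begin{align}
H(z)\,[\Pi-R(z)U\Pi]&=F(z),\label{3.1}\\
[\Pi-\Pi UR(z)]\,H(z)&=F(z),\qquad \Pi^\perp=R(z)H(z)-R(z)U\Pi.\label{3.2}
\end{align}
Let $f$ be as in Lemma \ref{l2.1} and put $\rho=\nu([E-\ez,E+\ez])$. On the whole
disc,
\begin{equation}\label{3.3}
f(z)\le C\tau^d\log\tau.
\end{equation}

Suppose that $z$ is real. Then $H(z)=e^{-ize\cdot x}(H-E)e^{ize\cdot x}$, so the
projection $P=\one_{[-\ez,\ez]}(H(z))\in\cn$ has trace $\rho$. If $u$ is in the
range of $P$, then \eqref{3.2} gives $\|\Pi^\perp u\|\le\frac14\|u\|$ and
$$
\|F(z)\Pi u\|\le\tfrac54\ez\|u\|\le\tfrac53\ez\|\Pi u\|.
$$
It follows that the projection $P'=\one_{[0,2\ez]}(|F(z)|)$ of $\Pi\cn\Pi$ is
injective on the range of $P$. By the polar decomposition of $P'P$, we get
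$\ct(P')\ge\rho$. Therefore
\begin{equation}\label{3.4}
f(z)\le-2\rho\log(1/\ez)+C\tau^d\log\tau,\qquad z\in[-2\tau,2\tau].
\end{equation}

Now take $z=i\tau$. Let $P''=\one_{[0,t]}(|F(i\tau)|)\in\Pi\cn\Pi$, where
$t=\frac12\tau^{-b}$, and let $J=\Pi-R(i\tau)U\Pi$. By the hypothesis and
\eqref{3.1},
$$
P''=\Pi JP''=\Pi GF(i\tau)P''+\Pi KJP''.
$$
Thus $\|P''\|_2\le\frac12\|P''\|_2+\frac54\|\Pi K\|_2$, and so
$\ct(P'')\le7\|\Pi K\|_2^2$. Consequently,
\begin{equation}\label{3.5}
f(i\tau)\ge-14\|\Pi K\|_2^2\log(1/\ez)-Cb\,\tau^d\log\tau.
\end{equation}

In the half disc $\{|z|<2\tau,\ {\rm Im}\,z>0\}$, the harmonic measure of the
diameter seen from $i\tau$ is an absolute constant $c_0>0$. By Lemma \ref{l2.1},
\eqref{3.3} and \eqref{3.4},
$$
f(i\tau)\le-2c_0\rho\log(1/\ez)+C\tau^d\log\tau .
$$
Comparing this with \eqref{3.5} proves Proposition \ref{p3.1}.
\end{proof}

\section{Parametrices at complex momenta\label{s4}}

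In this section $V$ satisfies Assumptions (A), (B) and (C). We fix a unit vector
$e$ such that, for some $c>0$,
\begin{equation}\label{4.1}
|n\cdot e|\ge c|n|^{-d}\qquad\text{for all }n\in\zz^d\setminus\{0\};
\end{equation}
almost every $e$ has this property. All objects below are families indexed by
large $\tau$ and by $|E|\le E_0$. The letters $\ell,L,t$ denote fixed real powers
of $\tau$, with $\ell,L\ge1$.

\subsection{Almost local operators}

\begin{defn}\label{d4.1}
Let $\cs(\ell)$ be the class of multipliers $m$ that act by convolution with a
complex measure $\mu$ satisfying
$$
\int_{\rr^d}(1+|y|/\ell)^N\,d|\mu|(y)\le C_N\tau^{\gamma}
\qquad\text{for all }N,
$$
for some $\gamma$ independent of $N$. Let $\cp(\ell)\subset\cn$ be the algebra of
finite sums of monomials
$$
m_0Um_1U\cdots Um_k,\qquad k\ge0,\quad m_i\in\cs(\ell),
$$
where the number and the degrees of the monomials do not depend on $\tau$ or
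$E$.
\end{defn}

Each $W\in\cp(\ell)$ has norm bounded by a power of $\tau$, uniformly in
$\omega$. The above monomial acts by
\begin{equation}\label{4.2}
u\mapsto\int\Phi_y(x)\,u(x-y_0-\cdots-y_k)\,d\mu_0(y_0)\cdots d\mu_k(y_k),
\end{equation}
where $\Phi_y(x)=\prod_{i=0}^{k-1}U(x-y_0-\cdots-y_i)$. We need two operations on
$\cp(\ell)$.

The {\it mean} $\la W\ra$ is the average of the translates of $\ee W$ by
$x\in Q$. It is obtained by replacing $\Phi_y$ in \eqref{4.2} with the constant
$\int_Q\ee\Phi_y(x)\,dx$. Hence $\la W\ra\in\cs(\ell)$.

For $\eta\in(0,1]$, the {\it truncation} $W^\eta$ is obtained by restricting each
$\mu_i$ in \eqref{4.2} to $|y_i|\le\ell\tau^\eta/(k+1)$. It enlarges supports by
at most $\ell\tau^\eta$, and $\|W-W^\eta\|=\negl$ uniformly in $\omega$.

\begin{defn}\label{d4.2}
For $W\in\cp(\ell)$, we write $W\prec t$ if, for all $\gamma,\delta>0$ and
$p\ge1$,
$$
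\sup_B\big(\ee\|\one_BW\|^p\big)^{1/p}\ls\tau^\delta t,
$$
where $B$ runs over all cubes of side at most $\tau^\gamma$.
\end{defn}

\begin{lem}\label{l4.1}
Let $W_1,W_2\in\cp(\ell)$ with $W_1\prec t_1$ and $W_2\prec t_2$, and let
$\delta>0$.

{\rm(i)} $W_1W_2\prec t_1t_2$.

{\rm(ii)} $|\partial_\xi^\alpha\la W_1\ra|\ls\tau^\delta t_1\ell^{|\alpha|}$ for
every multi-index $\alpha$.

{\rm(iii)} If $m\in\cs(\ell)$ is supported in $\{|\xi|\le20\tau\}$, then
$$
\|W_1mW_2\|_2\ls\tau^\delta t_1t_2\|m\|_2+\negl .
$$
\end{lem}

\begin{proof}
For (i), we may assume that $B$ has side at least $\ell\tau$. Truncating $W_1$,
we find $\|\one_BW_1W_2\|\le\|\one_BW_1\|\|\one_{3B}W_2\|+\negl$, and we apply the
H\"older inequality.

For (ii), let $\sigma=\la W_1^\eta\ra$ and tile $\rr^d$ by cubes $B$ of side
$\ell\tau^\eta$. Then $\one_B\sigma=\one_B\sigma\one_{3B}$ and
$\|\one_B\sigma\|\ls\tau^\eta t_1$. Summing squares over the tiles gives
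$\sup|\sigma|\ls\tau^\eta t_1$. The kernel of $\sigma$ is supported in
$|y|\le\ell\tau^\eta$, so the Bernstein inequality yields
$|\partial^\alpha\sigma|\ls\tau^\eta t_1(\ell\tau^\eta)^{|\alpha|}$. Every
derivative of $\la W_1\ra-\sigma$ is $\negl$. It remains to take $\eta$ small.

For (iii), note that the kernel of $m$ is bounded by a power of $\tau$. Hence
$\|m-m^\eta\|_2=\negl$, and clearly $\|m^\eta\|_2\le\|m\|_2$. We may therefore
replace $W_1$ and $m$ by their truncations. Let $B$ be a cube with vertices in
$\zz^d$ and side between $\ell\tau$ and $2\ell\tau$. Then
$$
\|\one_BW_1^\eta m^\eta W_2\|_{S_2}
\le\|\one_BW_1^\eta\|\,\|\one_{3B}m^\eta\|_{S_2}\,\|\one_{5B}W_2\|,
$$
and (iii) follows from \eqref{2.1}.
\end{proof}

\subsection{Compression to the characteristic set}

Write $\xi=\xi_1e+\xi'$ with $\xi'\perp e$, and put
$$
s_*(\xi)=\frac{(\xi+i\tau e)^2}{\tau}
=2(|\xi'|-\tau)+2i\xi_1+\frac{(|\xi'|-\tau)^2+\xi_1^2}{\tau}.
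$$

\begin{defn}\label{d4.3}
A symbol $s$ is {\it admissible at scale $\ell$} if $s=s_*+\sigma$, where
$\sigma\in\cs(\ell)$ and, for every $\delta>0$,
$$
|\sigma|\ls\tau^{\delta-1},\qquad
|\partial^\alpha\sigma|\ls\tau^{\delta-1}\ell^{|\alpha|-1}\quad(|\alpha|\ge1).
$$
\end{defn}

Fix a smooth function $\varphi:\cc\to[0,1]$ that equals $1$ for $|w|\le1$ and $0$
for $|w|\ge2$. To a symbol $s$ admissible at scale $\ell$ we attach
\begin{equation}\label{4.3}
L=\tau^{1/2}\ell,\qquad \chi=\varphi(Ls),\qquad r=\frac{1-\chi}{s}.
\end{equation}

\begin{lem}\label{l4.2}
With the notation \eqref{4.3}, the following hold for large $\tau$.

{\rm(i)} $\chi,r\in\cs(L)$ and $|r|\le L$.

{\rm(ii)} On $\supp\chi$, we have $|\xi_1|+\big||\xi'|-\tau\big|\ls\tau^{-1/2}$.

{\rm(iii)} $\|\chi\|_2^2\ls\tau^{d-2}L^{-2}$.

{\rm(iv)} $\|\one_B\chi\|\ls h/L$ for every cube $B$ of side $h\ge1$.
\end{lem}

\begin{proof}
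On $\supp\chi$ we have $|s_*|\le2/L+|\sigma|\ls\tau^{-1/2}$. The imaginary and
real parts of $s_*$ are $2\xi_1$ and $(|\xi|^2-\tau^2)/\tau$, so (ii) follows.

The bound $|r|\le L$ is clear. For $|\xi|\le3\tau$ and $|\alpha|\ge1$, we have
$|\partial^\alpha(Ls)|\ls L^{|\alpha|}$. The functions $\varphi(w)$ and
$(1-\varphi(w))/w$ have bounded derivatives of all orders. Hence
$|\partial^\alpha\chi|\ls L^{|\alpha|}$ and $|\partial^\alpha r|\ls L^{|\alpha|+1}$
in this ball. In particular $\chi\in\cs(L)$. To treat $r$ at infinity, take a
smooth $\psi_0$ equal to $1$ for $|\xi|\le2$ and to $0$ for $|\xi|\ge3$, and let
$r_*=[1-\psi_0(\xi/\tau)]/s_*$. Then $\tau r_*(\tau\xi)$ is a fixed symbol of
order $-2$, whose kernel is integrable and rapidly decreasing. Thus
$r_*\in\cs(1)$. The function
$$
g=r-\sum_{i=0}^dr_*(-\sigma r_*)^i
$$
equals $(-\sigma/s_*)^{d+1}/s$ for $|\xi|\ge3\tau$. Therefore
$|\partial^\alpha g|\ls\tau^\gamma L^{|\alpha|}(1+|\xi|)^{-d-1}$ on $\rr^d$, with
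$\gamma$ independent of $\alpha$. Integration by parts shows that $g\in\cs(L)$.
Since $\cs(L)$ is an algebra, $r\in\cs(L)$. This proves (i).

Next write $\xi'=\varrho\theta$ with $|\theta|=1$. For fixed $\theta$, on the
square $|\xi_1|\le1$, $|\varrho-\tau|\le1$, the function $s$ differs from
$2(\varrho-\tau)+2i\xi_1$ by a function whose Lipschitz constant is at most $1$.
So the section of $\supp\chi$ at $\theta$ has diameter at most $4/L$. Integrating
in $\theta$ gives (iii), and also
\begin{equation}\label{4.4}
|\{\xi\in\supp\chi:\ |\xi-\zeta|\le1/h\}|\ls L^{-2}h^{2-d},
\qquad \zeta\in\rr^d,\ h\ge1.
\end{equation}
Finally, choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $B$, with
$\widehat\phi$ supported in $\{|\xi|\le1/h\}$, and with $|\widehat\phi|\ls h^d$.
If $v=\chi(D)u$, the Cauchy--Schwarz inequality and \eqref{4.4} give
$$
|\widehat{\phi v}(\zeta)|^2\ls h^{d+2}L^{-2}
\int_{|\xi-\zeta|\le1/h}|\widehat u(\xi)|^2\,d\xi .
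$$
Integration in $\zeta$ proves (iv).
\end{proof}

The next proposition is the only place where Assumptions (B) and (C) are used.

\begin{prop}\label{p4.1}
Let $s$ be admissible at scale $\ell$, and let $\chi$ be as in \eqref{4.3}. If
$W\in\cp(\ell)$, $\la W\ra=0$ and $W\prec t$, then
$\chi W\chi\prec\tau^{-1/2}t$.
\end{prop}

\begin{proof}
Fix $\gamma>0$, a cube $B$ of side at most $\tau^\gamma$, a number
$\eta\in(0,1]$ and an even integer $p\ge2$. Put $h=\ell\tau^\eta$. Since
$\la W\ra=0$, we have, up to an error of norm $\negl$,
$$
W=W^\circ+W^\flat,\qquad W^\circ=W^\eta-\ee W^\eta,\qquad
W^\flat=\ee W^\eta-\la W^\eta\ra .
$$

The operator $W^\flat$ is a finite sum of operators of the form \eqref{4.2}, in
which $\Phi_y$ is replaced by a periodic function with mean zero. By Assumption
(C), its Fourier coefficients decay faster than any power, uniformly in $y$. By
Lemma \ref{l4.2}(ii), $\chi e^{2\pi in\cdot x}\chi=0$ unless
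$|n\cdot e|\ls\tau^{-1/2}$. For $n\ne0$ this forces $|n|\gtrsim\tau^{1/(2d)}$, by
\eqref{4.1}. As translations commute with $\chi$, we conclude that
$\|\chi W^\flat\chi\|=\negl$.

We turn to $W^\circ$. Let $Q_n=h(n+Q)$, $n\in\zz^d$. Let $B'$ be the smallest
cube that is a union of cubes $Q_n$ and contains the $L\tau$-neighborhood of $B$.
Since $\chi\in\cs(L)$, we have $\|\one_B\chi(1-\one_{B'})\|=\negl$. It thus
suffices to estimate the sum of the operators
$$
x_n=\chi\one_{Q_n}W^\circ\chi=\chi\one_{Q_n}W^\circ\one_{3Q_n}\chi,
\qquad Q_n\subset B'.
$$
We split this sum into $4^d$ parts according to the class of $n$ modulo $4$, and
consider one part. The cubes $3Q_n$ are then at mutual distance at least $h$.

Let $w=\|\one_{B'}W^\circ\|$, so that $(\ee w^p)^{1/p}\ls\tau^\eta t$. Applying
Lemma \ref{l4.2}(iv) to $Q_n$ and to $3Q_n$, we obtain the operator inequalities
\begin{align*}
\sum_nx_n^*x_n&\le C\frac{h^2}{L^2}\,\chi(W^\circ)^*\one_{B'}W^\circ\chi
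\le C\frac{h^2}{L^2}\,w^2\,\chi\one_{3B'}\chi,\\
\sum_nx_nx_n^*&\le C\frac{h^2}{L^2}\,w^2\sum_n\chi\one_{Q_n}\chi
\le C\frac{h^2}{L^2}\,w^2\,\chi\one_{3B'}\chi .
\end{align*}
The operator $\chi\one_{3B'}\chi$ is a positive contraction. Its trace is
$\ls\tau^{\gamma'}$, where $\gamma'$ does not depend on $p$ or $\eta$. Hence, in
the notation of Lemma \ref{l2.2},
\begin{equation}\label{4.5}
\Sigma_p\ls\tau^{2\eta+\gamma'/p}\,\tau^{-1/2}t .
\end{equation}

We claim that $\Theta=\negl$. The number of terms in $\Theta$ is bounded by a
power of $\tau$, so it is enough to treat one of them, with distinct
$n_1,\dots,n_p$. Insert \eqref{4.2} for each copy of $W^\circ$, with $\Phi_y$
replaced by $\Phi_y^\circ=\Phi_y-\ee\Phi_y$. Inside the trace, two cyclically
consecutive multiplication operators $\one_{Q_{n_i}}\Phi^\circ_{y^{(i)}}$ are
separated by $\chi^2$ composed with a translation. The kernel of such an operator
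is bounded by $\|\chi\|_2^2$. Therefore the term is a finite sum of integrals of
\begin{equation}\label{4.6}
\ee\prod_{i=1}^p\Phi^\circ_{y^{(i)}}(v_i),\qquad v_i\in Q_{n_i},
\end{equation}
against deterministic measures whose total variation is bounded by a power of
$\tau$. Because of the truncation, the $i$-th factor in \eqref{4.6} is a
polynomial, of bounded degree and with bounded coefficients, in boundedly many
values of $V$ at points of $3Q_{n_i}$. The first factor has mean zero, so
\eqref{4.6} is its covariance with the product of the others. By Assumption (B),
this is $O(h^{-N})$ for every $N$. Since $h\ge\tau^\eta$, the claim follows.

The operator norm is dominated by the $S_p$ norm. Hence Lemma \ref{l2.2} and
\eqref{4.5} give
$$
\big(\ee\|\one_B\chi W\chi\|^p\big)^{1/p}\ls\tau^{2\eta+\gamma'/p}\,\tau^{-1/2}t .
$$
Taking $\eta$ small and $p$ large, and using the H\"older inequality for the
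lower moments, we obtain Proposition \ref{p4.1}.
\end{proof}

\subsection{Renormalization}

Let $\ell_j=\tau^{j/2}$ for $j\ge0$, and let $A_0=\tau^{-1}H(i\tau)=s_*+U/\tau$.

\begin{prop}\label{p4.2}
For each fixed $j\ge0$, there are a symbol $s_j$ admissible at scale $\ell_j$ and
an operator $W_j\in\cp(\ell_j)$ with
\begin{equation}\label{4.7}
\la W_j\ra=0,\qquad W_j\prec(\tau\ell_j)^{-1},
\end{equation}
such that $s_0+W_0=A_0$ and the operators $A_j=s_j+W_j$ satisfy
\begin{equation}\label{4.8}
A_{j+1}=(1-W_jr_j)\,A_j\,(1-r_jW_j\chi_j)\quad\text{on }H^2(\rr^d).
\end{equation}
Here $\chi_j$ and $r_j$ are attached to $s_j$ by \eqref{4.3}, with
$L=\ell_{j+1}$.
\end{prop}

\begin{proof}
For $j=0$, take $s_0=s_*+\la U\ra/\tau$ and $W_0=(U-\la U\ra)/\tau$. Suppose that
$s=s_j$ and $W=W_j$ have been found, and drop the index from $\chi_j$ and $r_j$.
Note that $r$ maps $L^2$ into $H^2$. Put
$$
Y=W\chi-WrW,\qquad Z=rW\chi .
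$$
Since $rs=1-\chi$, we have $(1-Wr)(s+W)=s+Y$ and
$$
(s+Y)(1-Z)=s+W',\qquad W'=\chi W\chi-WrW-YZ\in\cp(\ell_{j+1}).
$$
By Lemmas \ref{l4.1}(i) and \ref{l4.2}(i),
$$
Z\prec\tau^{-1/2},\qquad
WrW\prec\frac{\ell_{j+1}}{\tau^2\ell_j^2}=\frac1{\tau\ell_{j+1}},\qquad
Y\prec\frac1{\tau\ell_j},\qquad YZ\prec\frac1{\tau\ell_{j+1}} .
$$
Proposition \ref{p4.1} gives $\chi W\chi\prec(\tau\ell_{j+1})^{-1}$ as well. Hence
$W'\prec(\tau\ell_{j+1})^{-1}$. Set
$$
s_{j+1}=s+\la W'\ra,\qquad W_{j+1}=W'-\la W'\ra .
$$
By Lemma \ref{l4.1}(ii), $s_{j+1}$ is admissible at scale $\ell_{j+1}$, and
\eqref{4.7} holds for $j+1$.
\end{proof}

\begin{prop}\label{p4.3}
For every $a>0$ there is $b\ge1$ such that, for all large $\tau$ and all
$|E|\le E_0$, there are $G,K\in\cn$ with
$$
GH(i\tau)=1-K\ \text{ on }H^2(\rr^d),\qquad \|G\|\le\tau^b,\qquad
\|\Pi K\|_2^2\ls\tau^{-a}.
$$
\end{prop}

\begin{proof}
Fix integers $J,M\ge1$, to be chosen at the end, and put $L=\ell_{J+1}$. Iterating
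\eqref{4.8}, we get
$$
A_J=\Lambda A_0(1-Z),\qquad \Lambda,Z\in\cp(L),\qquad \Lambda\prec1,\quad
Z\prec\tau^{-1/2}.
$$
Here $Z$ is a signed sum of nonempty products of the operators $r_jW_j\chi_j$,
$j<J$. In particular, $Z$ maps $L^2$ into $H^2$. Writing $s_j=s_*+\sigma_j$, we
have
$$
A_0r_j=1-\chi_j+(U/\tau-\sigma_j)r_j .
$$
Therefore $A_0Z\in\cp(L)$ and $A_0Z\prec L$.

Let $X=-r_JW_J$, so that $X\prec\tau^{-1/2}$ and $r_JA_J=1-X-\chi_J$. Put
$X_M=\sum_{i<M}X^i$ and $Z_M=\sum_{i<M}Z^i$. Then
$$
X_Mr_J\Lambda A_0(1-Z)=1-X^M-X_M\chi_J .
$$
Multiply this identity by $1-Z$ on the left and by $Z_M$ on the right, and set
$G_0=(1-Z)X_Mr_J\Lambda$. Since $(1-Z)Z_M=1-Z^M$, we obtain $G_0A_0=1-K_1-K_2$ on
$H^2$, where
\begin{align*}
K_1&=Z^M-G_0(A_0Z)Z^{M-1}+(1-Z)X^MZ_M,\\
K_2&=(1-Z)X_M\,\chi_J\,Z_M .
\end{align*}
By Lemmas \ref{l4.1}(iii) and \ref{l4.2}(iii),
$$
\|K_2\|_2^2\ls\tau^{d-1}L^{-2}=\tau^{d-2-J}.
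$$
Since $G_0\prec L$, we have $K_1\prec L^2\tau^{-(M-1)/2}$. Let
$\psi(\xi)=\psi_0(\xi/(5\tau))$, with $\psi_0$ as in the proof of Lemma \ref{l4.2}.
Then $\psi\in\cs(1)$ and $\Pi\psi=\Pi$, and Lemma \ref{l4.1}(iii) yields
$$
\|\Pi K_1\|_2^2\le\|\psi K_1\|_2^2\ls\tau^{d+1}L^4\tau^{1-M}=\tau^{d+2J+4-M}.
$$
Choose $J\ge a+d$ and then $M\ge a+d+2J+4$. Finally, let $G=G_0/\tau$ and
$K=K_1+K_2$. As $G\in\cp(L)$, its norm is bounded by a power of $\tau$, uniformly
in $\omega$. This finishes the proof of Proposition \ref{p4.3}.
\end{proof}

\section{Continuity of the density of states\label{s5}}

In this section we prove the two main results.

\subsection{Rapidly decaying correlations}

\begin{thm}\label{t5.1}
Let $d\ge2$ and let $V$ satisfy Assumptions {\rm(A)}, {\rm(B)} and {\rm(C)}. For
all $E_0>0$ and $\kappa\in(0,1)$, there is a constant $C$ such that
$$
\nu([E-\ez,E+\ez])\le C\,[\log(1/\ez)]^{-\kappa}
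$$
whenever $|E|\le E_0$ and $0<\ez<1/2$. In particular, the integrated density of
states is continuous on $\rr$.
\end{thm}

\begin{proof}
Choose $a>0$ with $a/(a+d)>\kappa$. By Propositions \ref{p3.1} and \ref{p4.3},
$$
\nu([E-\ez,E+\ez])\ls\tau^{-a}+\frac{\tau^d\log\tau}{\log(1/\ez)}
$$
for all large $\tau$. For small $\ez$, take $\tau=[\log(1/\ez)]^{1/(a+d)}$. For the
remaining $\ez$, any fixed large $\tau$ will do.
\end{proof}

\subsection{A condition on the covariance in dimension five}

Let $\la V\ra=\int_Q\ee V(x)\,dx$ and $\widetilde V=V-\la V\ra$. The next theorem
uses neither (B) nor (C). Cancellation comes instead from an average over the
direction $e$, a device that Haberman and Tataru \cite{ht} used for the
Calder\'on problem.

\begin{thm}\label{t5.2}
Let $d=5$ and let $V$ satisfy Assumption {\rm(A)}. Suppose that, for some
$\beta\in(1,2)$ and all $R\ge1$,
\begin{equation}\label{5.1}
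\int_Q\ee\bigg|\frac1{R^d}\int_{x+[0,R]^d}\widetilde V(y)\,dy\bigg|^2dx
\le CR^{-\beta}.
\end{equation}
Then the conclusion of Theorem \ref{t5.1} holds for every
$\kappa<(\beta-1)/(\beta+4)$.
\end{thm}

\begin{proof}
The function $y\mapsto\int_Q\ee[\widetilde V(x)\widetilde V(x+y)]\,dx$ is
continuous and positive definite. It is therefore the Fourier transform of a
finite symmetric positive measure $\mu$. The left side of \eqref{5.1} is
$\int|\widehat{\one_Q}(R\zeta)|^2\,d\mu(\zeta)$, so
\begin{equation}\label{5.2}
\mu(\{|\zeta|\le h\})\ls h^\beta,\qquad h>0.
\end{equation}
For bounded multipliers $m_1$ and $m_2$, we have
\begin{equation}\label{5.3}
\|m_1\widetilde Vm_2\|_2^2=\ct(|m_1|^2\widetilde V|m_2|^2\widetilde V)
=\frac1{(2\pi)^d}\iint|m_1(\xi)|^2|m_2(\xi+\zeta)|^2\,d\xi\,d\mu(\zeta).
\end{equation}
This follows from the kernels when $|m_1|^2$ and $|m_2|^2$ are Schwartz
functions, and from the normality of $\ct$ in general.

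Write $H(i\tau)=S+\widetilde V$, where $S(\xi)=(\xi+i\tau e)^2+\la V\ra-E$. Let
$M=1+4V_0$ and
$$
\chi=\one_{\{|S|\le1/\tau\}},\quad P=\one_{\{|S|\le M\}},\quad
r_1=\frac{P-\chi}S,\quad r_2=\frac{1-P}S .
$$
Since $\|r_2\widetilde V\|\le1/2$, the operator $N=(1+r_2\widetilde V)^{-1}$ has
norm at most $2$. We have the identities
$$
1-P=r_2H(i\tau)-r_2\widetilde V,\qquad
P=\chi+r_1H(i\tau)-r_1\widetilde VP-r_1\widetilde V(1-P).
$$
The first one gives $1=Nr_2H(i\tau)+NP$. Substituting the second one for $P$, and
then the first one for $1-P$, we get $GH(i\tau)=1-K$, where
$$
G=N(r_1+r_2-r_1\widetilde Vr_2),\qquad
K=N(\chi-r_1\widetilde VP+r_1\widetilde Vr_2\widetilde V).
$$
Thus $\|G\|\ls\tau$ and
\begin{equation}\label{5.4}
\|K\|_2\ls\|\chi\|_2+\|r_1\widetilde V(1+|S|)^{-1}\|_2 .
\end{equation}
For large $\tau$ and $0<\lambda\le M$, the set $\{|S|\le\lambda\}$ has measure
$\ls(\lambda/\tau)^2\tau^{d-2}=\lambda^2\tau$. Hence $\|\chi\|_2^2\ls1/\tau$ and
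$\|r_1\|_2^2\ls\tau\log\tau$.

We now apply \eqref{5.3} to the last term in \eqref{5.4} and average over
$e\in S^4$. By rotation invariance, this is the same as keeping $e$ fixed and
replacing $\zeta$ by $h\theta$, where $h=|\zeta|$ and $\theta$ is uniform on $S^4$.
Observe that
$$
S(\xi+h\theta)=S(\xi)+h^2+2h(\xi\cdot\theta+i\tau e\cdot\theta).
$$
On $\supp r_1$, the component of $\xi$ orthogonal to $e$ has length comparable to
$\tau$. The projection of $\theta$ onto a plane has a bounded density. So
$\xi\cdot\theta+i\tau e\cdot\theta$ has a density $\ls\tau^{-2}$, supported in a
disc of radius $\ls\tau$. For a fixed $\beta'\in(\beta,2)$, it follows that
$$
\int_{S^4}\frac{d\theta}{(1+|S(\xi+h\theta)|)^2}
\ls\min\Big\{1,\frac{\log(2+\tau h)}{(\tau h)^2}\Big\}\ls(1+\tau h)^{-\beta'}.
$$
By \eqref{5.2}, $\int(1+\tau|\zeta|)^{-\beta'}d\mu(\zeta)\ls\tau^{-\beta}$. Hence,
for each $E$ and each large $\tau$, there is a direction $e$ for which
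$\|K\|_2^2\ls\tau^{1-\beta}\log\tau$. The constants in Proposition \ref{p3.1} do
not depend on $e$, so
$$
\nu([E-\ez,E+\ez])\ls\Big[\tau^{1-\beta}+\frac{\tau^5}{\log(1/\ez)}\Big]\log\tau .
$$
The choice $\tau=[\log(1/\ez)]^{1/(\beta+4)}$ proves Theorem \ref{t5.2}.
\end{proof}

\begin{rem}\label{r5.1}
Condition \eqref{5.1} holds if $|{\rm Cov}(V(x),V(y))|\le C(1+|x-y|)^{-\beta}$.
Indeed, $\ee\widetilde V$ is periodic with mean zero, so its averages over cubes
of side $R$ are $O(1/R)$. Ergodicity alone gives only that the left side of
\eqref{5.1} tends to zero, which is not enough for the above argument.
\end{rem}

\section{Applications to random and deterministic potentials\label{s6}}

In this section we check the hypotheses of Theorem \ref{t5.1} for several models.
A field has {\it range of dependence} $R$ if its restrictions to any two sets at
distance greater than $R$ are independent.

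\begin{cor}\label{c6.1}
Let $d\ge2$. The conclusion of Theorem \ref{t5.1} holds in each of the following
cases.

{\rm(i)} $V$ satisfies Assumption {\rm(A)}, has a translation invariant law and
has a finite range of dependence.

{\rm(ii)} $V(x)=V_{\rm per}(x)+\sum_{n\in\zz^d}u(x-n,\omega_n)$, where
$V_{\rm per}$ is real, smooth and $\zz^d$-periodic, the $\omega_n$ are independent
with an arbitrary common distribution, $u$ is real and measurable, and the
functions $u(\cdot,\omega_0)$ lie in a bounded subset of the Schwartz space.

{\rm(iii)} $V=g(u*\mathfrak m)$, where $g:\rr\to\rr$ is bounded and Lipschitz, $u$
is real, bounded and measurable and decays faster than any power, and
$\mathfrak m$ is a homogeneous Poisson point process or a Gaussian white noise.
\end{cor}

\begin{proof}
Assumption (C) holds by Remark \ref{r2.1}. In case (i), Assumption (B) is
immediate. In cases (ii) and (iii), define $V_R$ by cutting $u$ off to the ball of
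radius $R/2$. Then $V_R$ is bounded uniformly in $R$, has range of dependence $R$,
and satisfies $\sup_x\ee|V(x)-V_R(x)|=O(R^{-N})$ for every $N$. Replacing $V$ by
$V_R$, with $R=\frac12\min_{i,j}|x_i-y_j|$, proves (B).
\end{proof}

Case (ii) contains the displacement model $u(x,\omega_0)=u_0(x-\omega_0)$ and the
alloy model $u(x,\omega_0)=\omega_0u_0(x)$, with bounded $\omega_0$. The
distribution of $\omega_0$ may be supported on two points, and $u_0$ may change
sign.

In the last example, $\Omega$ is a compact manifold, so the whole potential is
determined by finitely many real parameters. Let $\Gamma$ be a cocompact lattice
in ${\rm SL}_{d+1}(\rr)$, and equip $\Omega={\rm SL}_{d+1}(\rr)/\Gamma$ with its
invariant probability measure. For $x=(x^1,\dots,x^d)\in\rr^d$, put
$$
a_x={\rm diag}\big(e^{x^1},\dots,e^{x^d},e^{-x^1-\cdots-x^d}\big).
$$
The exponential multiple mixing theorem of Bj\"orklund, Einsiedler and Gorodnik
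\cite{beg} gives, for each $k$, constants $C,c>0$ and $q\in\nn$ such that
\begin{equation}\label{6.1}
\bigg|\ee\prod_{i=1}^k\phi_i(a_{x_i}\omega)-\prod_{i=1}^k\ee\phi_i\bigg|
\le Ce^{-c\min_{i\ne j}|x_i-x_j|}\prod_{i=1}^k\|\phi_i\|_{C^q}
\end{equation}
for all $\phi_1,\dots,\phi_k\in C^\infty(\Omega)$ and $x_1,\dots,x_k\in\rr^d$.

\begin{cor}\label{c6.2}
Let $d\ge2$ and let $v\in C^\infty(\Omega)$ be real. Then the conclusion of
Theorem \ref{t5.1} holds for $V(\omega,x)=v(a_x\omega)$.
\end{cor}

\begin{proof}
Only Assumption (B) needs a proof. Fix $k$, $l$ and a small $\delta\in(0,1/2)$,
and let $R=\min_{i,j}|x_i-y_j|\ge1$. By the pigeonhole principle, there is
$h\in[c_1R,R]$, with $c_1=c_1(k,l,\delta)>0$, such that no distance between two of
the $k+l$ points lies in $(\delta h,h)$. The points then fall into groups of
diameter at most $\delta h$ and at mutual distance at least $h$. No group contains
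both an $x_i$ and a $y_j$.

The product of the values of $V$ over one group has the form $\phi(a_x\omega)$,
where $x$ belongs to the group and $\|\phi\|_{C^q}\le Ce^{C\delta h}$, with $C$
independent of $\delta$. Apply \eqref{6.1} to each of the three expectations that
make up the covariance. The main terms cancel, and the error is
$O(e^{-ch+C\delta h})$. For $\delta$ small, this decays exponentially in $R$,
which proves Corollary \ref{c6.2}.
\end{proof}

\end{document}
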